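\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,microtype}
\usepackage[shortlabels]{enumitem}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{known}{Theorem}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{question*}{Question}

\newcommand{\Zb}{\mathbb Z}
\newcommand{\Rb}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\SL}{SL}

\title{Quantitative orbit equivalence for Bernoulli shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over a finitely generated group with infinitely many ends, such as a non-abelian free group, all non-trivial Bernoulli shifts are shown to be sub-$L^1$-orbit equivalent. The same method determines exactly which integrability conditions force an orbit equivalence of $\Zb$-actions to preserve entropy, answering a question of Carderi, Joseph, Le Ma\^itre, and Tessera.
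\end{abstract}

\maketitle

\section{Introduction}

Over a sofic group, Bernoulli shifts with different base entropies are never conjugate \cite{Bow10,KL11}. Whether they can be orbit equivalent depends on the group. They always are when the group is infinite and amenable \cite{Dye59,OW80}, and Popa's superrigidity theorem \cite{Pop07} implies that they never are when it is $\SL_3(\Zb)$. The general problem of deciding when entropy survives an orbit equivalence was posed by Bowen \cite[Question~13]{Bow20}, who also found the basic non-amenable examples in which it does not \cite{Bow11}.

\begin{known}\label{thm:Bowen}
Let $\Lambda$ be a countably infinite amenable group and let $\Gamma$ be a countable group. Then all non-trivial Bernoulli shifts over $\Lambda*\Gamma$ are orbit equivalent. In particular, this holds over free groups.
\end{known}

The proof coinduces an orbit equivalence from the amenable free factor. It therefore does not apply to groups such as $\SL_2(\Zb)$ or $\SL_3(\Zb)*\SL_3(\Zb)$.

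A finer version of the problem asks how large the cocycles of an orbit equivalence have to be in order to change the entropy. The following results address it (the terminology is recalled in Section~\ref{sec:prelim}).

\begin{known}\label{thm:previous}
Consider free ergodic probability measure preserving (p.m.p.) actions.
\begin{itemize}
\item For finitely generated amenable groups, integrable orbit equivalence preserves entropy \cite{Aus16}.
\item For $\Zb$, entropy is preserved by $\omega$-orbit equivalence whenever $\log n=O(\omega(n))$ \cite{CJLMT23,KL24}. It is not preserved when $\omega(n)$ is $\log n$ divided by an iterated logarithm \cite{Cor25}.
\item For finitely generated free groups, bounded orbit equivalence preserves the $f$-invariant, and so distinguishes Bernoulli shifts of different finite base entropies \cite{BL22}.
\end{itemize}
\end{known}

By the second item, an orbit equivalence that is coinduced from $\Zb$ to a free group cannot change the base entropy if its cocycles have a logarithmic moment. Nothing in the two theorems says whether this is a feature of free groups or of coinduction.

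\begin{question*}
Given a finitely generated group, for which functions $\omega$ can Bernoulli shifts of different base entropies be $\omega$-orbit equivalent?
\end{question*}

For $\Zb$, with ergodic transformations in place of Bernoulli shifts, this is \cite[Question~1.5]{CJLMT23}. Our main theorem shows that over free groups, and over many others, every sublinear function will do.

\begin{main}[Theorem~\ref{thm:main}]\label{thm:A}
Let $G$ be a finitely generated group with infinitely many ends. Then all non-trivial Bernoulli shifts over $G$ are pairwise sub-$L^1$-orbit equivalent.
\end{main}

Infinite base entropy is allowed. For every sofic $G$, the statement becomes false if sub-$L^1$ is replaced by $L^1$ (Remark~\ref{rem:sharp}). The theorem covers $\SL_2(\Zb)$ and every free product of two non-trivial finitely generated groups other than the infinite dihedral group. For a group like $\SL_3(\Zb)*\SL_3(\Zb)$, even the existence of an orbit equivalence is, as far as we know, new.

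A small change in the construction closes the gap in the second item of Theorem~\ref{thm:previous}, and so settles the question from \cite{CJLMT23}.

\begin{main}[Theorem~\ref{thm:main}]\label{thm:B}
Let $\omega$ be non-decreasing with $\liminf_n\omega(n)/\log n=0$. Then all non-trivial Bernoulli shifts over $\Zb$ are pairwise $\omega$-orbit equivalent. Consequently, for non-decreasing $\omega$, entropy is an invariant of $\omega$-orbit equivalence of free ergodic $\Zb$-actions if and only if $\log n=O(\omega(n))$.
\end{main}

We use the back and forth scheme that Naryshkin and Petrakos \cite{NP25}, drawing on \cite{KS79}, introduced for odometers, and that was extended to rank-one systems in \cite{CP26}. Both systems are fixed in advance, and one builds maps in the two directions that invert each other more and more accurately. Each new map disturbs the previous one on a set of measure $O(1/\ell)$ and by a distance $O(\ell)$. The implied constants may depend on all earlier choices, since the scale $\ell$ is chosen last, and the price $O(\omega(O(\ell))/\ell)$ is negligible for any sublinear $\omega$.

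What has to be supplied is a move of this size that transfers a definite amount of information. We write the larger shift as the smaller one together with some extra layers, and cut the Cayley graph at a random set of places of density about $1/\ell$. In front of each cut we read a word of length $\ell$ in an extra layer. We then replace the branch behind the cut by another branch, on which the smaller shift happens to spell that same word. Exponential growth provides such a branch within distance $O(\ell)$, and the move can be arranged to preserve the Bernoulli measure exactly. Reattaching edges along paths that are themselves left alone is a form of edge sliding, familiar from the theory of cost \cite{Gab00} and used for Markov chains over free groups in \cite{Bow18}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $G$ is an infinite group with a finite symmetric generating set $\Sigma\not\ni e$. We write $|g|$ for the word length and $B_n$ for the ball of radius $n$ about $e$. The Cayley graph has edges $\{g,gs\}$ with $s\in\Sigma$, so left translations are automorphisms of it. The set of edges with exactly one endpoint in $A\subseteq G$ is denoted by $\partial A$.

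\subsection{Quantitative orbit equivalence}

An \emph{orbit equivalence} between free p.m.p.\ actions of $G$ on $(X,\mu)$ and $(Y,\nu)$ is a measure isomorphism $\phi\colon X\to Y$ that carries almost every orbit onto an orbit. Its \emph{cocycle} is determined by
\[
\phi(gx)=\lambda_\phi(g,x)\phi(x).
\]
It satisfies $\lambda_\phi(gg',x)=\lambda_\phi(g,g'x)\lambda_\phi(g',x)$, and for a composition we have
\begin{equation}\label{eq:chain}
\lambda_{\phi'\phi}(g,x)=\lambda_{\phi'}(\lambda_\phi(g,x),\phi(x)).
\end{equation}

\begin{definition}
For a non-decreasing function $\omega\colon\Zb_{\ge0}\to\Rb_{\ge0}$, put
\[
\|\phi\|_\omega=\max_{s\in\Sigma}\int_X\omega(|\lambda_\phi(s,x)|)\,d\mu(x).
\]
We call $\phi$ an \emph{$\omega$-orbit equivalence} if $\|\phi\|_\omega$ and $\|\phi^{-1}\|_\omega$ are finite, and \emph{integrable} (or $L^1$) if this holds for $\omega(n)=n$. We call it \emph{bounded} if $\lambda_\phi(s,\cdot)$ and $\lambda_{\phi^{-1}}(s,\cdot)$ are essentially bounded for all $s\in\Sigma$. Two actions are \emph{sub-$L^1$-orbit equivalent} if they are $\omega$-orbit equivalent for each non-decreasing $\omega$ with $\omega(n)/n\to0$.
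\end{definition}

In \cite{DKLMT22,NP25} the argument of $\omega$ may be rescaled by a constant. We will not need this freedom.

\subsection{Bernoulli shifts}

The \emph{Bernoulli shift} with base a standard probability space $(K,\kappa)$ is the action on $(K^G,\kappa^G)$ given by $(gx)(v)=x(g^{-1}v)$. We refer to $x(v)$ as the \emph{label} of $v$. The \emph{base entropy} is the Shannon entropy of $\kappa$, taken to be $\infty$ unless $\kappa$ is purely atomic. The shift is \emph{non-trivial} if the base entropy is positive, in which case it is essentially free. We use the following theorem of Ornstein \cite{Orn70a,Orn70b} and Stepin \cite{Ste75}.

\begin{theorem}\label{thm:Stepin}
If $G$ has an element of infinite order, then Bernoulli shifts over $G$ with the same base entropy, finite or infinite, are conjugate.
\end{theorem}

\begin{remark}\label{rem:sharp}
If $G$ is sofic, a Bernoulli shift $\alpha$ of finite base entropy is never integrably orbit equivalent to a Bernoulli shift $\beta$ of infinite base entropy. (The analogous fact for $\Zb$ is noted in \cite{CJLMT23}.) Indeed, realize both actions on the same orbits, and consider the partition that records the $\alpha$-label of $x$ at $e$ together with the elements $g_s$, $s\in\Sigma$, for which $\alpha(s)x=\beta(g_s)x$. Its $\beta$-name determines its $\alpha$-name, so it generates for $\beta$. It has finite entropy, because the $|g_s|$ are integrable and $G$ grows at most exponentially. By \cite{KL11}, $\beta$ has no such partition.
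\end{remark}

\subsection{Ends}

A group with infinitely many ends contains a non-abelian free subgroup, as a consequence of Stallings' theorem \cite{Sta71}. It is thus non-amenable, so there is $\iota>0$ with
\begin{equation}\label{eq:Cheeger}
|\partial F|\ge\iota|F|\quad\text{for all finite }F\subseteq G.
\end{equation}
We also need the following classical observation.

\begin{lemma}\label{lem:ends}
If $G$ has more than one end, there are $A\subseteq G$ and $t\in G$ such that $A$ and $A^c$ are infinite and connected, $\partial A$ is finite, and $t^k\in A$ if and only if $k\ge1$.
\end{lemma}

\begin{proof}
Take a ball $B$ about $e$ whose complement has at least two infinite components, and let $A$ be one of them. Then $A^c$ is infinite and connected, $\partial A$ is finite, and $e\notin A$. It suffices to find $t\in A$ with $tA\subseteq A$.

Choose $a$ and $b$ with $aB\subseteq A$ and $bB\cap(A\cup B)=\emptyset$. The connected set $A^c$ misses $aB$, so it is disjoint from $aA$ or contained in it. In the first case take $t=a$; in the second, $aA^c\subseteq A$. Likewise, $A\cup B$ is contained in $bA$ or disjoint from it. In the first case take $t=b^{-1}$; in the second, $bA\cup\{b\}\subseteq A^c$. If the second case occurs both times, take $t=ab$.
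\end{proof}

\section{The main result}

In this section, $G$ either has infinitely many ends or is $\Zb$ with its usual generators. We put $L_\ell=\ell$ in the first case and $L_\ell=2^{6\ell}$ in the second. Fix $0<h<h'\le\infty$. Theorem~\ref{thm:Stepin} lets us choose convenient models for the shifts with these base entropies.

\begin{definition}\label{def:models}
Choose $0<h_0<\min(h/2,\log2)$ and a finite or countable set $I$ with $|I|h_0=h'-h$. Let $(Y,\nu)$ be the product of the following Bernoulli shifts, which we call \emph{layers}:
\begin{itemize}
\item for each $j\ge j_0$, a $\{0,1\}$-valued layer $m_j$ in which $1$ has probability $2^{-j}$, where $j_0$ is so large that these layers have total base entropy less than $h/2$;
\item a $\{0,1\}$-valued layer $y$ of base entropy $h_0$;
\item one more layer, which brings the total base entropy up to $h$.
\end{itemize}
Let $(X,\mu)$ be the product of $Y$ with further layers $z_i$, $i\in I$, each distributed like $y$. It has base entropy $h'$. Let $\pi\colon X\to Y$ be the projection, and let $\zeta_i\colon X\to\{0,1\}$ be the label of $e$ in the layer $z_i$.
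\end{definition}

\begin{definition}
Let $\cB$ be the group of bounded orbit equivalences from $X$ to itself. Each $\Phi\in\cB$ defines an action $\alpha_\Phi(g)=\Phi^{-1}g\Phi$ on $X$ with the same orbits as the shift. For $\Phi,\Phi'\in\cB$, put
\begin{align*}
\rho(\Phi,\Phi')={}&\mu\{x:\pi\Phi(x)(e)\ne\pi\Phi'(x)(e)\}\\
&+\sum_{s\in\Sigma}\mu\{x:\alpha_\Phi(s)x\ne\alpha_{\Phi'}(s)x\}.
\end{align*}
\end{definition}

This is a right-invariant pseudometric. Writing $g$ as a product of generators and using $\pi\Phi(x)(g)=\pi\Phi(\alpha_\Phi(g^{-1})x)(e)$, we get
\begin{equation}\label{eq:rho}
\begin{aligned}
\mu\{x:\alpha_\Phi(g)x\ne\alpha_{\Phi'}(g)x\}&\le|g|\,\rho(\Phi,\Phi'),\\
\mu\{x:\pi\Phi(x)(g)\ne\pi\Phi'(x)(g)\}&\le(|g|+1)\,\rho(\Phi,\Phi').
\end{aligned}
\end{equation}

The next lemma constructs the move described in the introduction.

\begin{lemma}\label{lem:move}
There are an integer $C$ and a number $\theta>0$ with the following property. For each $i\in I$ and all large $\ell$, there are $\Phi_\ell\in\cB$ and a Borel set $D_\ell\subseteq X$ such that:
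\begin{enumerate}
\item For $s\in\Sigma$, both $\lambda_{\Phi_\ell}(s,\cdot)$ and $\lambda_{\Phi_\ell^{-1}}(s,\cdot)$ have length at most $CL_\ell$, and equal $s$ outside a set of measure at most $C/\ell$.
\item $\rho(\Phi_\ell,\id)\to0$ as $\ell\to\infty$.
\item $\mu(D_\ell)\ge\theta$, and $D_\ell$ depends only on one layer $m_j$, where $j\to\infty$ as $\ell\to\infty$.
\item The function that equals $\zeta_i$ on $D_\ell$ and a blank symbol $\star$ elsewhere is a Borel function of $\pi\Phi_\ell$. Moreover, $\zeta_i\Phi_\ell=\zeta_i$ outside $D_\ell$, and $\zeta_{i'}\Phi_\ell=\zeta_{i'}$ for all $i'\ne i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $z=z_i$. In Steps 1--6 we assume that $G$ has infinitely many ends. Step~7 treats $\Zb$.

Take $A$ and $t$ from Lemma~\ref{lem:ends}. Choose an integer $r\ge|t|$ such that $B_r$ contains all endpoints of edges in $\partial A$, and such that those endpoints that lie in $A^c$ are joined to $e$ by paths in $A^c$ of length at most $r$. Choose an integer $R\ge2r$ with $|\partial A|/(R-r)\le\iota/2$. These choices do not depend on $\ell$.

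\medskip
\noindent\emph{Step 1: gates.}
Put
\[
T=\{t^k:|k|\le\ell\},\qquad W=TB_r,\qquad E=B_RTB_R.
\]
The set $W$ is connected. The set $E$ is symmetric, contains $B_{2R}$ and $WB_r$, and satisfies $\ell\le|E|\le3|B_R|^2\ell$. It also has the following convexity property:
\begin{equation}\label{eq:convex}
\text{if $u\in wE$ and $vA$ contains exactly one of $u,w$, then $v\in uE\cup wE$.}
\end{equation}
To see this, write $u=wbt^kb'$ with $b,b'\in B_R$ and $|k|\le\ell$. Join the points $w,wb,wbt^{\pm1},\dots,wbt^k,u$ successively by geodesics. The resulting path meets $vB_r$. If it does so in the first or last geodesic, then $v$ is within $R+r\le2R$ of $w$ or $u$. Otherwise $v$ is within $|t|+r\le R$ of $wbT$.

Choose $j$ with $\frac1{4|E|}<2^{-j}\le\frac1{2|E|}$. For large $\ell$ we have $j_0\le j<5\ell$. Given $x\in X$, call a vertex $v$ a \emph{mark} if $m_j(v)=1$, and a \emph{centre} if $m_{5\ell}(v)=1$. A \emph{gate} is a mark $v$ such that $vE$ contains no other mark. The probability $q$ that $e$ is a gate satisfies
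\begin{equation}\label{eq:q}
\frac1{8|E|}\le q\le\frac1\ell.
\end{equation}
Distinct gates $v,w$ are more than $2R$ apart, and the connected set $wW$ misses $vB_r$. Hence
\begin{equation}\label{eq:side}
wW\subseteq vA\quad\text{or}\quad wW\cap vA=\emptyset.
\end{equation}
An edge is \emph{cut} if it belongs to $v\,\partial A$ for some gate $v$, and \emph{uncut} otherwise.

Let $F_k$ be the set of vertices that can be reached from a given gate $v$ along at most $k$ uncut edges. There is a simple path of length $R$ that starts at $v$ and stays in $vA^c$, and its edges are uncut. So for $k\ge R$ the connected set $F_k$ has more than $R$ points. If $w$ is a gate and $wB_r$ meets $F_k$, it follows that $wB_R$ contains at least $R-r$ points of $F_k$. The balls $wB_R$ are disjoint, so at most $|\partial A||F_k|/(R-r)\le\iota|F_k|/2$ cut edges touch $F_k$. By \eqref{eq:Cheeger},
\[
|F_{k+1}|\ge\Big(1+\frac{\iota}{2|\Sigma|}\Big)|F_k|\qquad(k\ge R).
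\]
We can therefore fix $n=O(\ell)$, independent of $x$ and $v$, such that $|F_n|\ge2^{6\ell}$.

\medskip
\noindent\emph{Step 2: partners.}
Order the words of length at most $n$ in the alphabet $\Sigma$. The \emph{address} of a gate $v$ is the first such word that traces a path of uncut edges from $v$ to a centre, if there is one. The gates whose addresses lead to a given centre form a \emph{cell}. Gates in one cell have distinct addresses, and we order them accordingly.

The \emph{inner} and \emph{outer words} of a gate $v$ are
\[
\big(z(vt^{-k})\big)_{k=1}^\ell\quad\text{and}\quad\big(y(vt^{k})\big)_{k=1}^\ell,
\]
and the pair they form is the \emph{type} of $v$. In each cell, and for all $a\ne b$ and all $k$, we declare the $k$th gate of type $(a,b)$ and the $k$th gate of type $(b,a)$ to be \emph{partners}, provided that both exist. Let $\bar v$ be the partner of $v$, with $\bar v=v$ if there is none. Call $v$ \emph{bad} if its outer word differs from the inner word of $\bar v$. We claim that
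\begin{equation}\label{eq:bad}
\mu\{e\text{ is a bad gate}\}\le2^{2-\ell}.
\end{equation}

Given the marks, a gate has no address with probability at most $(1-2^{-5\ell})^{2^{6\ell}}\le2^{-\ell}$. For the other gates we use mass transport: the probability that $e$ belongs to a cell and has a given equivariant property is the expected number of gates with that property in a cell centred at $e$. Thus $e$ belongs to a cell of size at most $2^{4\ell}$ with probability at most $2^{4\ell}2^{-5\ell}=2^{-\ell}$.

Now condition on the marks and centres, and consider a cell of size $N>2^{4\ell}$. Different gates read their words from disjoint sets of coordinates. The types are therefore independent, with a common distribution satisfying $p_{ab}=p_{ba}$. If $N_{ab}$ counts the gates of type $(a,b)$ in the cell, the expected number of bad gates in it is at most
\[
\sum_{a,b}\mathbb E|N_{ab}-N_{ba}|\le\sum_{a,b}\sqrt{2Np_{ab}}\le2^\ell\sqrt{2N}\le2^{1-\ell}N.
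\]
By mass transport, such cells contribute at most $2^{1-\ell}$ to the left side of \eqref{eq:bad}. This proves the claim.

\medskip
\noindent\emph{Step 3: one switch.}
By a \emph{labelled copy of $G$} we mean a set with a free transitive right action of $G$ and a labelling by the base of $X$. We view it as a graph whose oriented edges are named by $\Sigma$. A labelled copy with a chosen root determines a point of $X$. Everything in Steps 1 and 2 commutes with left translations, and so makes sense in any labelled copy.

Let $v\ne\bar v$ be partners. They are joined by uncut edges, so $\bar v\notin vA$ and $v\notin\bar vA$. By \eqref{eq:side}, $\bar vW$ misses $vA$ and $vW$ misses $\bar vA$. The connected set $vA$ thus misses $\bar vB_r$ and contains the point $vt\notin\bar vA$, which shows that $vA\cap\bar vA=\emptyset$.

Let $\tau$ be the involution of $G$ that exchanges $vg$ with $\bar vg$ for all $g\in A$ and fixes all other points. To \emph{switch} the pair $\{v,\bar v\}$ is to replace right multiplication by the action
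\[
u*g=\tau(\tau(u)g),
\]
and to exchange the $y$-labels of the vertices $vt^k$ and $\bar vt^k$ for $1\le k\le\ell$. All other labels stay on their vertices. The result is again a labelled copy of $G$. Only the edges in $v\,\partial A$ and $\bar v\,\partial A$ change: for $g\notin A$ and $s\in\Sigma$ with $gs\in A$, the $s$-edges $vg\to vgs$ and $\bar vg\to\bar vgs$ are replaced by
\begin{equation}\label{eq:edges}
vg\to\bar vgs\quad\text{and}\quad\bar vg\to vgs,
\end{equation}
and likewise for their reverses (see Figure~\ref{fig:switch}).

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.85]
\foreach \s in {0,7}{
 \draw[thick] (\s,1.4)--node[above]{$a$}(\s+1.8,1.4);
 \draw[thick] (\s,0)--node[below]{$b$}(\s+1.8,0);
 \draw[thick] (\s+2.8,1.4)--node[above]{$b$}(\s+4.6,1.4) node[right]{$vA$};
 \draw[thick] (\s+2.8,0)--node[below]{$a$}(\s+4.6,0) node[right]{$\bar vA$};
 \fill (\s+1.8,1.4) circle (2pt) node[above]{$v$};
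 \fill (\s+1.8,0) circle (2pt) node[below]{$\bar v$};
 \draw[dashed] (\s+1.8,1.4) to[bend right=50] (\s+1.8,0);
}
\draw[red] (1.8,1.4)--(2.8,1.4) (1.8,0)--(2.8,0);
\draw[red] (8.8,1.4)--(9.8,0) (8.8,0)--(9.8,1.4);
\end{tikzpicture}
\caption{The cut edges (red) before and after a switch. Both pictures show the original labels. The dashed path is uncut.}\label{fig:switch}
\end{figure}

We claim that a switch preserves the gates, the uncut edges, and the types. Since it does not touch the centres, it then preserves cells and partners too.

Let $M$ be the set of marks. Transporting the new action by $\tau$, we must show that $\tau$ maps the gates of $M$ onto the gates of $\tau M$, both taken for right multiplication. First, $v$ is a gate of $\tau M$. For suppose that $u\in vE\setminus\{v\}$ and $\tau u\in M$. There are three cases, and each contradicts the fact that $v$ and $\bar v$ are gates of $M$.
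\begin{itemize}
\item If $u\notin vA\cup\bar vA$, then $\tau u=u\in vE\setminus\{v\}$.
\item If $u\in vA$, then $\tau u\in\bar vE\setminus\{\bar v\}$.
\item If $u\in\bar vA$, then $u\in\bar vE$ by \eqref{eq:convex}, as $\bar v\notin vE$. Hence $\tau u\in vE\setminus\{v\}$.
\end{itemize}
In the same way, $\bar v$ is a gate of $\tau M$. Next, let $u\ne w$ be marks with $u\in wE$. Neither lies in $vE\cup\bar vE$, so by \eqref{eq:convex} the map $\tau$ moves both by the same left translation. Thus $\tau u\in\tau(w)E$, and $\tau$ sends marks that are not gates to marks that are not gates. The same argument applies to $\tau M$, so the gates are preserved.

If $w$ is a gate other than $v$ and $\bar v$, then $\tau$ is a left translation on $wW$ by \eqref{eq:side}. Hence $w*g=wg$ for all $g\in W$. We also have $v*g=vg$ for $g\in W\setminus A$ and $v*g=\bar vg$ for $g\in W\cap A$, and symmetrically for $\bar v$. So the new edges \eqref{eq:edges} are exactly the new cut edges at $v$ and $\bar v$, and the uncut edges are unchanged. The outer word of $v$ is now read on the vertices $\bar vt^k$, to which we have moved it, and vice versa. All other words are read where they were before. This proves the claim.

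\medskip
\noindent\emph{Step 4: all switches at once.}
Switches of different pairs alter disjoint sets of edges and labels. By the last paragraph, the instructions for one of them are not affected by performing another, and switching a pair twice restores it. Consequently we may switch any finite set of pairs, in any order, and obtain a labelled copy of $G$ with the same gates, uncut edges, types, and partners.

Now switch all pairs. Every finite part of the resulting graph is already in its final state after finitely many switches, so the graph comes from a free right action of $G$, which we again denote by $*$. The endpoints of a removed edge $vg\to vgs$ are joined in the new graph by a path of length at most $2n+2r+1$: follow uncut edges from $vg$ through $v$ and $\bar v$ to $\bar vg$, and then use \eqref{eq:edges}. The new action is therefore transitive, and we have a labelled copy of $G$. Gates, types, and partners are determined within a bounded distance, so they are still unchanged. For every gate $v$,
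\begin{equation}\label{eq:windows}
v*t^{-k}=vt^{-k}\quad\text{and}\quad v*t^k=\bar vt^k\qquad(1\le k\le\ell).
\end{equation}

Let $S(x)\in X$ be the new copy rooted at $e$, so that $S(x)(g)$ is the new label of $e*g$. Then $S$ is a Borel involution of $X$. Since the construction commutes with left translations,
\[
S(u^{-1}x)=g^{-1}S(x)\quad\text{whenever }u=e*g.
\]
So $S$ maps orbits onto orbits. For $s\in\Sigma$ we have $|\lambda_S(s^{-1},x)|\le2n+2r+1$. Also, $\lambda_S(s^{-1},x)=s^{-1}$ unless the edge $\{e,s\}$ is cut, which has probability at most $|B_r|q\le|B_r|/\ell$.

\medskip
\noindent\emph{Step 5: $S$ preserves $\mu$.}
The old and new edges together form a connected locally finite graph on $G$. This graph does not change if some of the pairs are switched beforehand. Define $S_k(x)$ like $S(x)$, but switch only those pairs that have a member within distance $k$ of $e$ in this graph. Then $S_k$ is a Borel involution.

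Partition $X$ into countably many Borel sets according to the finite set of pairs that $S_k$ switches. On each piece, $S_k$ agrees with a fixed map that permutes the coordinates within each layer, and such maps preserve $\mu$. Being a bijection, $S_k$ preserves $\mu$. For all $x$ and $g$ we have $S_k(x)(g)=S(x)(g)$ when $k$ is large, so $S$ preserves $\mu$ as well. Thus $S\in\cB$.

\medskip
\noindent\emph{Step 6: the map $\Phi_\ell$.}
Let $\Theta\colon X\to X$ exchange the inner and outer words of every gate. It is an involution that commutes with the shift. It preserves $\mu$ because, given the marks, it permutes independent and identically distributed coordinates. Put
\[
\Phi_\ell=\Theta S,\qquad D_\ell=\{x:t^k\text{ is a gate for some }1\le k\le\ell\}.
\]
Property (1) follows from Step 4. The index $k$ in the definition of $D_\ell$ is unique, so $\mu(D_\ell)=\ell q\ge1/(24|B_R|^2)$ by \eqref{eq:q}. This gives (3).

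By \eqref{eq:windows}, the labels carried by the vertices after both operations are
\begin{equation}\label{eq:labels}
y^{\rm new}(\bar vt^k)=z(vt^{-k}),\qquad z^{\rm new}(vt^{-k})=y(vt^k)
\end{equation}
for gates $v$ and $1\le k\le\ell$, and all other labels are unchanged. In particular, the $y$-label of $e$ changes only if $e=vt^k$ for a bad gate $v$ and some $1\le k\le\ell$. By \eqref{eq:bad} this has probability at most $\ell\,2^{2-\ell}$, which together with (1) gives (2).

Finally, \eqref{eq:windows} shows that for $1\le k\le\ell$, the vertex $t^k$ is a gate for $x$ if and only if it is a gate for $\Phi_\ell(x)$. In that case, by \eqref{eq:windows} and \eqref{eq:labels}, $\zeta_i(x)$ is the $y$-label of $t^{2k}$ in $\Phi_\ell(x)$. This is the first assertion of (4), and the others are contained in \eqref{eq:labels}.

\medskip
\noindent\emph{Step 7: the case $G=\Zb$.}
We keep multiplicative notation, with generator $t$. Put $E=\{t^k:|k|\le2\ell\}$ and $n=2^{6\ell}$, and regard all edges as uncut. Define marks, centres, gates, and partners as before. Balls of radius $n$ have at least $2^{6\ell}$ points, so \eqref{eq:q} and \eqref{eq:bad} hold.

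To switch $\{v,\bar v\}$, let $\tau$ exchange $vt^k$ with $\bar vt^k$ for $1\le k\le\ell$ only. Pass to the action $u*g=\tau(\tau(u)g)$, and exchange the labels of these vertices in both layers $y$ and $m_{5\ell}$. The two segments contain no marks and carry no inner words. So, after transport by $\tau$, all marks, centres, and words are where they were before, and gates, types, and partners are preserved.

Each switch changes four edges, and different switches change different edges. Performing all of them conjugates the action by an involution of $G$ that moves points by at most $2n$. As in Steps 4 and 5, this defines an involution $S\in\cB$ that satisfies \eqref{eq:windows}. Its cocycle at a generator $s$ has length at most $4n+1$, and equals $s$ outside a set of measure $2q$. Step 6 now applies, with $\mu(D_\ell)\ge1/40$. The only difference is that the $m_{5\ell}$-label of $e$ may change. For that to happen it must equal $1$ before or after, which has probability at most $2^{1-5\ell}$, so (2) still holds.
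\end{proof}

From now on, fix $\delta>0$ and a non-decreasing function $\omega$ with
\begin{equation}\label{eq:omega}
\liminf_{n\to\infty}\frac{\omega(n)}{\log|B_n|}=0.
\end{equation}
For an integer $c\ge1$, the largest $\ell$ with $cL_\ell\le n$ is comparable to $\log|B_n|$. Hence
\begin{equation}\label{eq:price}
\liminf_{\ell\to\infty}\frac{\omega(cL_\ell)}{\ell}=0\quad\text{for every integer }c\ge1.
\end{equation}

\begin{definition}
Let $\cB_\delta$ be the set of $\Phi\in\cB$ for which both $\|\Phi\|_\omega$ and $\|\Phi^{-1}\|_\omega$ are less than $\omega(1)+\delta$. For $\Phi\in\cB$ and a Borel map $f$ from $X$ to a finite set $P$, put
\[
\err(f,\Phi)=\inf_{\psi}\mu\{x:f(x)\ne\psi\pi\Phi(x)\},
\]
where $\psi$ ranges over the Borel maps $Y\to P$.
\end{definition}

The infimum is the same if $\psi$ is required to depend on the labels of finitely many vertices. By \eqref{eq:rho}, it follows that $\err(f,\cdot)$ is upper semicontinuous with respect to $\rho$.

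\begin{lemma}\label{lem:back}
Let $\Phi\in\cB_\delta$, let $f$ be a Borel map from $X$ to a finite set, and let $\eta>0$. Then there is $\Phi'\in\cB_\delta$ with $\rho(\Phi,\Phi')<\eta$ and $\err(f,\Phi')<\eta$.
\end{lemma}

\begin{proof}
We first estimate the price of one move. Let $\Phi'\in\cB_\delta$, and let $d$ bound the lengths of the cocycles of $\Phi'$ and its inverse on $\Sigma$. Take $\Phi_\ell$ from Lemma~\ref{lem:move} and put $\Phi''=\Phi_\ell\Phi'$. By \eqref{eq:chain}, the cocycle identity, and property (1), the cocycles of $\Phi''$ and its inverse have length at most $dCL_\ell$ on $\Sigma$. For the same reasons, each of the identities
\[
\lambda_{\Phi''}(s,x)=\lambda_{\Phi'}(s,x),\qquad
\lambda_{(\Phi'')^{-1}}(s,x)=\lambda_{(\Phi')^{-1}}(s,\Phi_\ell^{-1}x)
\]
holds outside a set of measure at most $d|B_d|C/\ell$. Both norms thus increase by at most $d|B_d|C\,\omega(dCL_\ell)/\ell$. By \eqref{eq:price}, $\Phi''\in\cB_\delta$ for infinitely many $\ell$. Moreover, $\rho(\Phi'',\Phi')=\rho(\Phi_\ell,\id)\to0$.

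Choose $k$ and a finite set $J\subseteq I$ such that, outside a set of measure $\eta/2$, the value $f(x)$ is a Borel function of
\begin{equation}\label{eq:coords}
\pi\Phi(x)(g)\quad\text{and}\quad\zeta_i(g^{-1}\Phi(x))\qquad(g\in B_k,\ i\in J).
\end{equation}
Fix $\eps>0$ with $(|J|+1)|B_k|(k+2)\eps<\eta/2$. We will repeatedly modify a map $\Phi'\in\cB_\delta$ and Borel functions $f_i\colon X\to\{0,1,\star\}$, $i\in J$, while maintaining the following conditions:
\begin{enumerate}[(i)]
\item $\rho(\Phi,\Phi')<\eps$, and $\err(f_i,\Phi')<\eps$ for all $i\in J$;
\item $\zeta_i\Phi=f_i$ wherever $f_i\ne\star$, and $\zeta_i\Phi=\zeta_i\Phi'$ wherever $f_i=\star$.
\end{enumerate}
We start with $\Phi'=\Phi$ and $f_i\equiv\star$.

Suppose that $U=\{f_i=\star\}$ has measure at least $\eps$ for some $i\in J$. Apply Lemma~\ref{lem:move} to this $i$. Replace $\Phi'$ by $\Phi''=\Phi_\ell\Phi'$, where $\ell$ is large and such that $\Phi''\in\cB_\delta$, and redefine $f_i$ to be $\zeta_i\Phi'$ on $U\cap(\Phi')^{-1}D_\ell$. Property (4) shows that (ii) persists. It also shows that the new $f_i$ is a function of the old $f_i$ and of $\pi\Phi''$, so that its error with respect to $\Phi''$ is no larger than that of the old $f_i$. By upper semicontinuity, (i) persists when $\ell$ is large enough.

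The set $\Phi'(U)$ can be approximated by sets that depend on finitely many layers. By property (3),
\[
\limsup_{\ell\to\infty}\mu\big(\Phi'(U)\setminus D_\ell\big)\le(1-\theta)\mu(U).
\]
For large $\ell$, the modification therefore multiplies $\mu\{f_i=\star\}$ by at most $1-\theta/2$. After finitely many modifications we have $\mu\{f_i=\star\}<\eps$ for all $i\in J$. Then there are Borel maps $\psi_i$ on $Y$ with
\[
\mu\{\zeta_i\Phi\ne\psi_i\pi\Phi'\}<2\eps.
\]

It remains to recover the quantities \eqref{eq:coords} from $\pi\Phi'$. Let $g\in B_k$. By \eqref{eq:rho}, we have $\pi\Phi(x)(g)=\pi\Phi'(x)(g)$ outside a set of measure $(k+1)\eps$. Outside a set of measure $(k+2)\eps$ we have
\[
\zeta_i(g^{-1}\Phi(x))=\zeta_i\Phi(\alpha_\Phi(g^{-1})x)=\zeta_i\Phi(\alpha_{\Phi'}(g^{-1})x)=\psi_i(g^{-1}\pi\Phi'(x)).
\]
Summing over $g$ and $i$ gives $\err(f,\Phi')<\eta$, by the choice of $\eps$.
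\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be $\Zb$ or a finitely generated group with infinitely many ends, and let $\omega\colon\Zb_{\ge0}\to\Rb_{\ge0}$ be a non-decreasing function that satisfies \eqref{eq:omega}. Then for any two non-trivial Bernoulli shifts over $G$ and any $\delta>0$, there is an orbit equivalence $\phi$ between them with
\[
\|\phi\|_\omega\le\omega(1)+\delta\quad\text{and}\quad\|\phi^{-1}\|_\omega\le\omega(1)+\delta.
\]
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:Stepin}, we may assume that the base entropies differ and that the shifts are $X$ and $Y$ from Definition~\ref{def:models}. Fix finite-valued Borel maps $p_1,p_2,\dots$ on $X$ that together separate points, each being a function of the next.

We choose maps $\Psi_n\in\cB_\delta$ and numbers $\eta_n>0$ inductively, starting with $\Psi_0=\id$ and $\eta_0=1$. We abbreviate $\phi_n=\pi\Psi_n$ and $\alpha_n=\alpha_{\Psi_n}$. Stage $n\ge1$ has three parts.
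\begin{enumerate}[I.]
\item \emph{The map forth.} By Lemma~\ref{lem:back}, choose $\Psi_n\in\cB_\delta$ with $\rho(\Psi_{n-1},\Psi_n)<\eta_{n-1}$ and $\err(p_n,\Psi_n)<2^{-n}$.
\item \emph{The map back.} Choose $k_n\ge n$ and a Borel map $\psi_n$ on $Y$, depending only on the labels in $B_{k_n}$, such that $\mu\{p_n\ne\psi_n\phi_n\}<2^{-n}$. Enlarge $k_n$ so that $\lambda_{\Psi_n}(s,\cdot)$ takes its values in $B_{k_n}$ for all $s\in\Sigma$.
\item \emph{The next tolerance.} Choose $\eta_n\le\eta_{n-1}/2$ with $2|B_{k_n}|(2k_n+1)\eta_n<2^{-n}$.
\end{enumerate}
We have $\sum_{m\ge n}\rho(\Psi_m,\Psi_{m+1})<2\eta_n$. By \eqref{eq:rho} and III, outside a set of measure $2^{-n}$,
\begin{equation}\label{eq:stable}
\alpha_m(g)x=\alpha_n(g)x\quad\text{and}\quad\phi_m(x)(g)=\phi_n(x)(g)\qquad(m\ge n,\ g\in B_{k_n}).
\end{equation}
By the Borel--Cantelli lemma, almost every $x$ satisfies both \eqref{eq:stable} and $p_n(x)=\psi_n\phi_n(x)$ for all large $n$. Define $\beta(g)x$ and $\phi(x)(g)$ to be the eventual values of $\alpha_n(g)x$ and $\phi_n(x)(g)$.

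The full group of the shift on $X$ is a complete metric group in the uniform metric. So $\beta$ is a p.m.p.\ action of $G$ whose orbits are contained in those of the shift. Each $\phi_n$ sends $\mu$ to $\nu$ and satisfies $\phi_n\alpha_n(g)=g\phi_n$. Hence $\phi$ sends $\mu$ to $\nu$ and satisfies $\phi\beta(g)=g\phi$.

For almost every $x$ we have $p_n(x)=\psi_n\phi(x)$ for all large $n$. Thus $\phi$ is injective on a conull set, and is a conjugacy between $\beta$ and the shift on $Y$.

Let $s\in\Sigma$. For almost every $x$ and all large $n$, part II and \eqref{eq:stable} give
\[
sx=\alpha_n(\lambda_{\Psi_n}(s,x))x=\beta(\lambda_{\Psi_n}(s,x))x
\]
and
\[
\beta(s)x=\alpha_n(s)x=\lambda_{\Psi_n^{-1}}(s,\Psi_nx)\,x.
\]
The first identity shows that $\beta$ has the same orbits as the shift on $X$, so $\phi$ is an orbit equivalence. The two identities then say that, for almost every $x$ and all large $n$,
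\[
\lambda_\phi(s,x)=\lambda_{\Psi_n}(s,x)\quad\text{and}\quad\lambda_{\phi^{-1}}(s,\phi x)=\lambda_{\Psi_n^{-1}}(s,\Psi_nx).
\]
Since $\Psi_n\in\cB_\delta$ for every $n$, Fatou's lemma gives both bounds.
\end{proof}

If $G$ has infinitely many ends, then $\log|B_n|$ is comparable to $n$, and Theorem~\ref{thm:A} follows. If $G=\Zb$, it is comparable to $\log n$. This gives the first assertion of Theorem~\ref{thm:B}, and the second follows by combining it with Theorem~\ref{thm:previous}.

The switches in Lemma~\ref{lem:move} need arbitrarily large sets with boundary of bounded size. A one-ended non-amenable group has none, apart from cofinite sets. Surface groups are the first test case, since they are measure equivalent to free groups.

\begin{problem}
Let $G$ be the fundamental group of a closed orientable surface of genus at least $2$. Are all non-trivial Bernoulli shifts over $G$ orbit equivalent? If so, are they sub-$L^1$-orbit equivalent?
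\end{problem}

\end{document}
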